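\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\hks}{h_{\mathrm{KS}}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
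\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Entropy bounds for dispersing billiards]{Entropy of semiclassical measures for dispersing billiards in arbitrary dimension and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For dispersing billiards with finite horizon in any dimension, we prove a hyperbolic dispersion estimate which holds through arbitrarily many glancing collisions. We deduce a uniform positive lower bound on the entropy of semiclassical measures, so that eigenfunctions cannot concentrate entirely on periodic orbits. For measures which do not charge grazing orbits, the entropy is at least half the sum of the positive Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Dirichlet eigenfunctions of a dispersing (Sinai) billiard,
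\begin{equation}\label{eigen}
 -h^2\Delta u_h=u_h,\quad u_h|_{\partial X}=0,\quad \|u_h\|_{L^2}=1
 \quad\text{on}\quad X=\Big(\RR^d\setminus\bigcup_{K\in\KK}K^\circ\Big)\Big/\Gamma .
\end{equation}
Here $\Gamma$ is a lattice and $\KK$ is a locally finite, $\Gamma$-invariant family of disjoint compact convex bodies, the \emph{scatterers}. Their boundaries are smooth, with positive definite second fundamental form. We assume \emph{finite horizon}: every straight line meets the interior of a scatterer. Any $d\ge2$ is allowed, and our main interest is $d\geq3$.

A \emph{semiclassical measure} is a measure $\mu$ such that $\la\Op(a)u_h,u_h\ra\to\int a\,d\mu$ for all $a\in C_c^\infty(T^*X^\circ)$, along a sequence of solutions of \eqref{eigen} with $h\to0$. It is a probability measure on $S^*X$ invariant under the billiard flow, in which tangent rays continue straight (see \cite{GL,Bu}). We write $\hks(\mu)$ for its Kolmogorov--Sinai entropy.

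Our main result extends Anantharaman's theorem \cite{An} to these billiards.

\begin{theorem}\label{thm_main}
There is $c>0$, depending only on $X$, such that every semiclassical measure satisfies
\[
 \hks(\mu)\ge c .
\]
\end{theorem}

In particular, complete scarring on periodic orbits is impossible.

\begin{corollary}\label{cor}
There is $\delta>0$ such that every semiclassical measure gives mass at most $1-\delta$ to the union of all periodic orbits. If $\gamma\subset X$ is a finite union of periodic trajectories, there are a neighborhood $U$ of $\gamma$ and $c_\gamma>0$ such that $\|u_h\|_{L^2(X\setminus U)}\geq c_\gamma$ for all solutions of \eqref{eigen}.
\end{corollary}

\begin{remark}
The table is not assumed to be generic or to have subexponential complexity. The orbits in Corollary \ref{cor} may be tangent to the scatterers any number of times.
\end{remark}

The same method gives an explicit bound in terms of Lyapunov exponents. For a symplectic matrix $A$, let $J(A)$ be the product of its singular values larger than $1$. Let $G\subset S^*X$ be the union of the orbits that are somewhere tangent to $\partial X$. Outside $G$ the flow has a transversal linearization $A_t$, and we put
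$\chi=\liminf_{t\to+\infty}t^{-1}\log J(A_t)$.
This is the sum of the positive Lyapunov exponents whenever Oseledets' theorem applies.

\begin{theorem}\label{thm_half}
There is $C$, depending only on $X$, such that every semiclassical measure satisfies
\[
 \hks(\mu)\ge\frac12\int_{S^*X\setminus G}\chi\,d\mu-C\mu(G).
\]
In particular $\hks(\mu)\geq\frac12\int\chi\,d\mu$ if $\mu(G)=0$.
\end{theorem}

By Poincar\'e recurrence, $\mu(G)=0$ is automatic when no orbit has infinitely many tangencies.

On closed manifolds with Anosov geodesic flow, positivity of the entropy is due to Anantharaman \cite{An}. Explicit bounds were found by Anantharaman--Nonnenmacher \cite{AN} and Anantharaman--Koch--Nonnenmacher \cite{AKN}, who conjectured the bound $\frac12\int\chi\,d\mu$. Rivi\`ere \cite{Ri} proved it for surfaces, where Dyatlov--Jin--Nonnenmacher \cite{DJN} also showed that $\mu$ has full support. For billiards one has quantum ergodicity \cite{GL,ZZ} and results on bouncing ball modes \cite{BZ,Ha,LZ}; see \cite{No} for a recent survey. We know of no published entropy bound for a dispersing billiard.

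These entropy bounds rest on a hyperbolic dispersion estimate, that is, on exponential decay of the propagator along a prescribed itinerary of logarithmic length. For convex obstacles such estimates are available under Ikawa's no-eclipse condition, which keeps trapped rays away from tangencies \cite{Ik,NSZ,Va}. In a closed billiard tangencies cannot be avoided. Even if $\mu$ is carried by one transversal orbit, the eigenfunction may visit the glancing region many times within a logarithmic time. Higher dimensions bring further difficulties. For $d\ge3$ the singularity sets of the billiard map can have unbounded curvature \cite{BCST} and exponential complexity \cite{BT}. For $d\ge4$ the free pointwise dispersive estimate already fails outside a single ball \cite{IL}.

We prove the dispersion estimate for all itineraries (Theorem \ref{thm_disp}). The Melrose--Taylor parametrix writes a glancing collision as a sharp cutoff, which casts the shadow, plus a remainder with small matrix elements between wave packets. Each piece propagates along a few Lagrangian relations. The classical quadratic form $\delta x\cdot\delta\xi$ (cf.\ \cite{Wo}) is almost monotone along all of them, including the diffractive one. Thus each occurrence of the remainder gains a small factor. Gains from successive diffractions along a microlocal itinerary were used for cone points by Baskin--Wunsch \cite{BW} and for Aharonov--Bohm solenoids by Yang \cite{Ya}, under hypotheses which exclude repeated forward diffraction. Here forward diffraction is represented by the sharp cutoff, and it gains nothing. We treat it by deforming the cutoff to the identity through a holomorphic family of contractions, and using subharmonicity of the norm.

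Several other tools come from earlier work. Quantum Poincar\'e maps go back to \cite{Bo,DS} (see also \cite{NSZ}), and wave packet matrices of Fourier integral operators are studied in \cite{CNR}. To pass from dispersion to entropy we use complex interpolation, in the manner of the multivariate Golden--Thompson inequality of Sutter--Berta--Tomamichel \cite{SBT}. This avoids any long-time Egorov theorem.

Section \ref{sec_prelim} collects the facts we need about one scatterer and about wave packets. Section \ref{sec_map} reduces \eqref{eigen} to a quantum map. Section \ref{sec_stab} proves the stability of diffracted trajectories, and Section \ref{sec_disp} the dispersion estimate. The results above are deduced in Section \ref{sec_ent}. Appendix \ref{app} estimates the Airy multiplier.

\subsection*{Future directions}
We do not know how to remove the term $C\mu(G)$ from Theorem \ref{thm_half}, because the subharmonicity argument retains only a fixed fraction of the decay rate. Tables with infinite horizon and intersecting scatterers, as in the hard sphere gas, are also not covered.

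\section{Preliminaries}\label{sec_prelim}
We use the semiclassical calculus of \cite{Zw}, with classical symbols of order zero. Put $m=d-1$. Constants $C,c>0$ depend only on the table unless we say otherwise. Estimates hold for $h$ below a threshold which may depend on all other choices.

\subsection{Lines and the scattering matrix}
We identify $T^*\Sph^m$ with the space of oriented lines in $\RR^d$, so that
\[
 \mathcal Ef(y)=(2\pi h)^{-m/2}\int_{\Sph^m}e^{iy\cdot\omega/h}f(\omega)\,d\omega
\]
is microlocalized along the lines in $\WF(f)$. For a scatterer $K$, let $\sigma_K(\ell)$ be the reflection of $\ell$ at its first point in $K$, with $\sigma_K(\ell)=\ell$ if $\ell$ misses $K$. The map $\sigma_K$ is a homeomorphism which fixes the tangent lines. Away from them it is smooth and symplectic.

Let $S_K$ be the Dirichlet scattering matrix of the single obstacle $K$ at frequency $1/h$. It is unitary on $L^2(\Sph^m)$, and we normalize it to be the identity in the absence of an obstacle. We use two standard consequences of geometric optics and propagation of singularities \cite{MS,MT}. In both, $u$ is bounded in $L^2_{\rm loc}$ and $(h^2\Delta+1)u=O(h^\infty)$.

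\begin{enumerate}
\item[(F1)] If $u$ is defined near a segment of a line $\ell$, then $u=\mathcal Ef$ microlocally along the oriented segment. The \emph{amplitude} $f$ is bounded in $L^2$ and microlocally unique near $\ell$. If $f$ has semiclassical measure $\nu$, then $\mathcal Ef$ has measure $d\nu\,dt$, where $t$ is arc length.
\item[(F2)] The wavefront relation of $S_K$ lies in the graph of $\sigma_K$. Microlocally, $S_K$ is the identity on lines missing $K$ and a Fourier integral operator on lines meeting $K^\circ$. Suppose that $u$ is defined near a piece of trajectory passing $K$ and vanishes on $\partial K$ there. Then its amplitudes before and after $K$ satisfy $f^+=S_Kf^-$ microlocally.
\end{enumerate}

\subsection{The glancing normal form}
Put $A_\pm=(\Ai\mp i\Bi)/2$, let $\Theta$ be the indicator function of $(0,\infty)$, and define
\[
 \mm=-A_-/A_+=1-\Ai/A_+,\qquad \rr=\mm-\Theta .
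\]
On the real axis $|\mm|=1$ and $|\rr|\le2$. The Airy asymptotics give
\begin{equation}\label{airy}
 \rr(\tau)=\rr_0(\tau)+q(\tau)e^{-\frac43i|\tau|^{3/2}},
\end{equation}
where $\rr_0$ is bounded and rapidly decreasing, and $q$ is a symbol of order zero supported in $\tau\le-1$ with $q'\in L^1$.

The next factorization is a form of results of Melrose--Taylor \cite{MT} and Farris \cite{Fa}. We recall how it follows from the parametrix.

\begin{proposition}\label{prop_nf}
Let $\ell_0$ be tangent to $K$. There are symplectomorphisms $\kappa_\pm$ from a neighborhood of $0\in T^*\RR^m$ to neighborhoods of $\ell_0$, and Fourier integral operators $F_\pm$ quantizing them, elliptic near $0$, such that
\begin{equation}\label{nf}
 S_K=F_+\,\mm(h^{1/3}D_{x_1})\,F_-^{-1}\quad\text{microlocally near }(\ell_0,\ell_0).
\end{equation}
The line $\kappa_-(x,\xi)$ misses $K$ exactly when $\xi_1>0$. On that set $\kappa_+=\kappa_-$, and $F_+=F_-$ microlocally.
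\end{proposition}

\begin{proof}
Let $\ell_0$ have direction $\omega_0$ and touch $K$ at $y_0$. The Melrose--Taylor construction (\cite{MT,Zw90}; see also \cite[Section 2]{SS} and \cite[Section 2.2]{Iv}) provides smooth real phases $\theta,\zeta$ and symbols $a,b$. They are defined for $y\notin K^\circ$ near $y_0$ and $\xi\in\RR^m$ near $0$, and have the following properties.
\begin{itemize}
\item On $\partial K$ we have $\zeta=\xi_1$ and $b=0$, and $\zeta$ has negative derivative along the normal pointing out of $K$.
\item The symbol $a$ is elliptic, $\nabla\theta(y_0,0)=\omega_0$, and $\theta|_{\partial K}$ has nondegenerate mixed Hessian.
\item On $\{\zeta\le0\}$ we have $|\nabla\theta|^2-\zeta|\nabla\zeta|^2=1$ and $\nabla\theta\cdot\nabla\zeta=0$.
\item For a solution $A$ of the Airy equation, let
$\mathcal G[A]=e^{i\theta/h}\big(aA(h^{-2/3}\zeta)+h^{1/3}bA'(h^{-2/3}\zeta)\big)$.
Then $(h^2\Delta+1)\mathcal G[A]$ has the same form, with symbols vanishing to all orders in $h$ on $\{\zeta\le0\}$.
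\end{itemize}
We may assume $\partial_\xi\theta(y_0,0)=0$. For $g$ microlocalized near $0$, with semiclassical Fourier transform $\hat g$, set
\[
 u=h^{-m/2-1/6}\int\big(\mathcal G[A_-]+\mm(h^{-2/3}\xi_1)\mathcal G[A_+]\big)\hat g(\xi)\,d\xi .
\]
The bracket vanishes on $\partial K$ and equals $\mathcal G[\Ai]-(\Ai/A_+)(h^{-2/3}\xi_1)\mathcal G[A_+]$. Since $\zeta\le\xi_1$, it is polynomially bounded and decays exponentially in $h^{-2/3}\zeta$ where $\zeta>0$. Hence $(h^2\Delta+1)u=O(h^\infty)$.

The covectors $\nabla\theta-s\nabla\zeta$ with $s^2=-\zeta$ parametrize the unit covectors near $(y_0,\omega_0)$ diffeomorphically. Along a ray, $\xi$ is constant and $\dot s=|\nabla\zeta|^2/2>0$. Where $\zeta<0$, the functions $\mathcal G[A_\pm]$ are WKB solutions with phases $\theta\pm\frac23(-\zeta)^{3/2}$, corresponding to $\pm s>0$.

Thus only $A_-$ contributes microlocally at a point of $\ell_0$ shortly before $y_0$, and only $A_+$ contributes shortly after. The amplitudes of $u$ at these points are $F_-g$ and $F_+\mm(h^{1/3}D_{x_1})g$, with $F_\pm$ elliptic Fourier integral operators. Now (F2) gives \eqref{nf}. A ray meets $\partial K$ when $s^2=-\xi_1$, so it misses $K$ exactly when $\xi_1>0$. There both $S_K$ and the multiplier are microlocally the identity.
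\end{proof}

We fix finitely many such normal forms which cover all tangent lines modulo $\Gamma$. Among the pairs $\big((x,\xi),(x+se_1,\xi)\big)$ we distinguish three relations:
\[
 \CC_0=\{s=0\},\qquad \CC_1=\{\xi_1=0\},\qquad \CC_2=\{4\xi_1=-s^2\}.
\]
They describe transmission, diffraction and reflection. By \eqref{airy} and \eqref{nf}, the graph of $\sigma_K$ lies in $(\kappa_-\times\kappa_+)\CC_0$ over the lines missing $K$, and in $(\kappa_-\times\kappa_+)\CC_2$ over the others.

\subsection{Wave packets}
For $z=(x,\xi)\in\RR^{2m}$ let $\phi_z(y)=(\pi h)^{-m/4}e^{i\xi\cdot y/h-|y-x|^2/2h}$, so that
\begin{equation}\label{resid}
 \Id=(2\pi h)^{-m}\int\la\,\cdot\,,\phi_z\ra\phi_z\,dz .
\end{equation}
We write $B\prec f$ if $|\la B\phi_z,\phi_{z'}\ra|\le f(z,z')$ for all $z,z'$. For a nonempty set $\Rel\subset\RR^{4m}$ put
\[
 \Omega_\Rel(z,z')=\big\la h^{-1/2}\dist((z,z'),\Rel)\big\ra^{-4m-1}.
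\]

\begin{lemma}\label{lem_fio}
Let $\Rel$ be the graph of a symplectomorphism $\kappa$ between bounded open subsets of $\RR^{2m}$, with $J(d\kappa)\ge\Lambda$. Let $F$ be a Fourier integral operator compactly microlocalized in $\Rel$, whose principal symbol has modulus at most $a>0$. Then for each $k\geq1$ and small $h$,
\[
 F\prec C_k\,a\,\Lambda^{-1/2}\,\Omega_\Rel^k,
\]
where $C_k$ depends only on $k$ and $m$.
\end{lemma}

\begin{proof}
For $z$ away from the microsupport, the matrix element is $O(h^\infty)$ with rapid decay in $z,z'$. For the other $z$, stationary phase (cf.\ \cite{CR}) writes $F\phi_z$ as a main term plus a remainder. The remainder contributes $O_{F,N}(h^{1/2})\la h^{-1/2}(z'-\kappa(z))\ra^{-N}$ for every $N$, which is acceptable for small $h$.

Up to a phase, the main term is the principal symbol times the image of $\phi_0$ under the metaplectic operator of $d\kappa(z)$, moved to $\kappa(z)$. Orthogonal symplectic maps reduce $d\kappa(z)$ to dilations by factors $\lambda_1,\dots,\lambda_m\geq1$. A Gaussian integral then bounds the contribution of the main term by
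\[
 a\prod_{i}\Big(\frac{2\lambda_i}{1+\lambda_i^2}\Big)^{1/2}e^{-D^2/2h}\le 2^{m/2}a\Lambda^{-1/2}e^{-D^2/2h},
\]
where $D$ is the distance from $(z,z')$ to the affine tangent space of $\Rel$ at $(z,\kappa(z))$. If $|z'-\kappa(z)|\le h^{1/3}$, then $\dist((z,z'),\Rel)\le D+O_F(h^{2/3})$. Otherwise $D\ge c_F|z'-\kappa(z)|$ shows that this contribution obeys the bound for the remainder.
\end{proof}

The corresponding bounds for the multipliers are proved in Appendix \ref{app}.

\begin{lemma}\label{lem_mult}
We have $\Theta(D_{x_1})\prec C(\Omega_{\CC_0}+\Omega_{\CC_1})$. If $0<\eps<1$, the points $z,z'$ stay in a bounded set, and $|\xi_1|,|\xi_1'|\le\eps$, then for small $h$
\[
 |\la\rr(h^{1/3}D_{x_1})\phi_z,\phi_{z'}\ra|\le C\eps^{1/4}(\Omega_{\CC_1}+\Omega_{\CC_2})(z,z').
\]
\end{lemma}

\section{Reduction to a quantum map}\label{sec_map}
In this section we turn an eigenfunction into an almost fixed vector of an almost contractive operator. We then show that decay estimates for this operator bound the entropy.

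Fix $\rho>0$ such that distinct scatterers are more than $10\rho$ apart, and write $d_K(\ell)=\dist(\ell,K)$. We identify a pair $(K,\ell)$ satisfying $d_K(\ell)\le2\rho$ with the unit vector at which $\ell$ enters the $3\rho$-neighborhood of $K$. Then
\[
 Y=\{(K,\ell):d_K(\ell)\le\rho\}/\Gamma
\]
is a cross section of the flow. Its return map is $P(K,\ell)=(K',\sigma_K\ell)$, where $K'$ is the next scatterer within distance $\rho$ of $\sigma_K\ell$. By finite horizon the return time satisfies $\rho\le t_P\le C$.

Let $\mu$ be the semiclassical measure of a sequence $u_h$. Writing $d\mu=d\nu\,dt$ defines a measure $\nu$ on the pairs with $d_K\le2\rho$. The probability measure $\bar\nu=\nu|_Y/\nu(Y)$ is $P$-invariant, and Abramov's formula reads
\begin{equation}\label{abramov}
 \hks(\mu)=\nu(Y)\,\hks(\bar\nu,P),\qquad \nu(Y)\ge c .
\end{equation}

Let $\mathcal H$ be the space of families $(v_K)_{K\in\KK}$ in $L^2(\Sph^m)$ with $v_{K+\gamma}=e^{-i\gamma\cdot\omega/h}v_K$ for $\gamma\in\Gamma$. Its squared norm is $\sum_{\KK/\Gamma}\|v_K\|^2$. We quantize symbols for one representative of each $\Gamma$-orbit and extend by translation. The operator $\mathbf S=(S_K)$ is unitary on $\mathcal H$.

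Let $0<\eta<\rho/4$. Choose a smooth $\vartheta$ with values in $[0,\pi/2]$, equal to $0$ on $[0,\rho+\eta]$ and to $\pi/2$ on $[\rho+2\eta,\infty)$, and put $\psi_K=\cos\vartheta(d_K)$. Let $0\le\tilde\psi_K\le1$ be a smooth function supported in $\{d_K<2\rho\}$ and equal to $1$ on $\supp\psi_K$. For $K\neq K'$ set
\[
 g_{KK'}=\tilde\psi_K\tilde\psi_{K'}\prod_{K''}\sin\vartheta(d_{K''})
\]
on lines which pass $K$ before $K'$, and $g_{KK'}=0$ elsewhere. The product runs over the scatterers whose $2\rho$-neighborhoods the line meets in between. These functions are smooth, and only finitely many are nonzero modulo $\Gamma$. Define
\[
 (\mathbf Wv)_{K'}=\sum_K\Op(\psi_K\psi_{K'}g_{KK'}^2)v_K,\qquad M=\mathbf W\mathbf S .
\]

\begin{proposition}\label{prop_map}
We have $\|M\|\le1+O(h)$. There are unit vectors $v\in\mathcal H$ with $Mv=v+O(h)$ whose semiclassical measure $\nu_\eta$ is proportional to $\psi_K^2\,\nu$. In particular $\nu_\eta\to\bar\nu$ in total variation as $\eta\to0$.
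\end{proposition}

\begin{proof}
Every half-line meets a scatterer, so telescoping gives
\begin{equation}\label{tele}
 \sum_{K'}\psi_{K'}^2g_{KK'}^2=\tilde\psi_K^2,\qquad \sum_K\psi_K^2g_{KK'}^2=\tilde\psi_{K'}^2 .
\end{equation}
For unit vectors $v,v'$, summing over pairs modulo $\Gamma$,
\[
 |\la\mathbf Wv,v'\ra|\le\sum\|\Op(\psi_{K'}g_{KK'})v_K\|\,\|\Op(\psi_Kg_{KK'})v'_{K'}\|+O(h).
\]
By Cauchy--Schwarz, \eqref{tele} and the sharp G\aa rding inequality, this is at most $1+O(h)$.

Lift $u_h$ to $\RR^d$. Let $f_K^-$ and $f_K^+$ be its amplitudes on entering and on leaving the $3\rho$-neighborhood of $K$. We define them near $\{d_K\le2\rho\}$ by (F1) and a partition of unity. Put $v_K=\Op(\psi_K)f_K^-$, which has measure $\psi_K^2\nu$. The function $\psi_K$ equals $1$ near the lines meeting $K$, so (F2) gives $S_Kv_K=\Op(\psi_K)f_K^++O(h^\infty)$. Lines in $\supp g_{KK'}$ are unobstructed between $K$ and $K'$, so $f_K^+=f_{K'}^-$ microlocally there. The second identity in \eqref{tele} now yields $Mv=v+O(h)$. It remains to normalize $v$.
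\end{proof}

\begin{lemma}\label{lem_ent}
Fix $T\geq1$ and a finite smooth partition of unity $\pi_\alpha\ge0$, constant outside a compact set. Put $\Pi_\alpha=\Op(\pi_\alpha)$ and $p_\alpha=\int\pi_\alpha\,d\nu_\eta$. Suppose there are real numbers $C_0$ and $E_\alpha$ such that, for every $A>0$, $n=\lceil A\log(1/h)\rceil$ and small $h$,
\begin{equation}\label{hyp}
 \|M^T\Pi_{\alpha_n}\cdots M^T\Pi_{\alpha_1}\|\le h^{-C_0}e^{-E_{\alpha_1}-\dots-E_{\alpha_n}}
\end{equation}
for all $\alpha_1,\dots,\alpha_n$. Then $-\sum p_\alpha\log p_\alpha\ge\sum p_\alpha E_\alpha$.
\end{lemma}

\begin{proof}
Take a positive probability vector $(q_\alpha)$, and set
\[
 V_\alpha=-\log q_\alpha-E_\alpha,\qquad D(s)=\sum_\alpha e^{-sV_\alpha}\Pi_\alpha,\qquad \Phi(s)=\la(M^TD(s))^nv,v\ra .
\]
The function $\Phi$ is entire and bounded on vertical strips. For $\re s=0$, the symbols of $D(s)$ form a bounded family and have modulus at most $1$. Thus $\|D(s)\|\le1+O(h)$ uniformly, and $|\Phi|\le1+o(1)$. For $\re s=1$, \eqref{hyp} gives $|\Phi|\le h^{-C_0}$. By the three lines theorem,
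\[
 |\Phi(t/n)|\le(1+o(1))e^{C_0t/A},\qquad 0<t<1 .
\]
On the other hand $D(t/n)=\Id-\frac tn\sum V_\alpha\Pi_\alpha+O(t^2/n^2)$. For $k\le nT$ we have $\|M^k\|\le1+o(1)$ and $M^kv=v+o(1)$, hence also $(M^k)^*v=v+o(1)$. Expanding the product gives
\[
 \Phi(t/n)=1-t\sum p_\alpha V_\alpha+O(t^2)+o(1),
\]
with $O(t^2)$ independent of $A$. Let $h\to0$, then $A\to\infty$, then $t\to0$. We obtain $\sum p_\alpha V_\alpha\ge0$. Finally let $q\to p$.
\end{proof}

\section{Stability of diffracted trajectories}\label{sec_stab}
In this section we attach classical relations to a microlocalized power of $M$, and estimate the sum over wave packet paths which follow them. We use a small parameter $\eps>0$ and a second parameter $r<\eps$, small in terms of $\eps$. The constants do not depend on $\eps$ or $r$.

\begin{definition}
A \emph{flight} from $K$ to $K'\ne K$ is a line which passes within $2\rho$ of $K$, later within $2\rho$ of $K'$, and meets no third scatterer in between. A \emph{flight operator} from $K$ to $K'$ is a compactly microlocalized pseudodifferential operator on $\Sph^m$ whose principal symbol has modulus at most $1$, and whose microsupport consists of such flights and has diameter at most $r$.
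\end{definition}

Distances between lines near $K$ are measured after translating $K$ to a fixed representative. Flight operators are always taken from a family which is finite modulo $\Gamma$. A \emph{word} of length $n$ is a product
\begin{equation}\label{word}
 W_nS_{K_n}W_{n-1}\cdots W_1S_{K_1}W_0,
\end{equation}
where $W_j$ is a flight operator from $K_j$ to $K_{j+1}$. We assume for now that $n=O(\log(1/h))$, so that $O(h^\infty)$ errors in the factors remain $O(h^\infty)$ in the product.

\subsection{Steps and branches}
By (F2), the word is $O(h^\infty)$ unless for each $1\le j\le n$ there is $\ell_j^-\in\WF W_{j-1}$ with $\ell_j^+=\sigma_{K_j}\ell_j^-\in\WF W_j$. Choose such lines, depending only on $(W_{j-1},W_j)$.

Step $j$ is \emph{glancing} if $\ell_j^-$ and $\ell_j^+$ are both within $\eps$ of one line tangent to $K_j$. In that case we replace both by this tangent line. Otherwise the step is \emph{regular}. By continuity of $\sigma_{K_j}$, the distance from $\ell_j^-$ to the tangent lines is then bounded below in terms of $\eps$.

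Let $y_j$ be the first point of $\ell_j^-$ in $K_j$, or its closest point to $K_j$ if it misses $K_j$. Take any $\ell_0^+\in\WF W_0$, and let $y_0$ be its closest point to $K_0$. The $j$-th \emph{chart} assigns coordinates $(x,\xi)\in\RR^{2m}$ to lines near $\ell_j^+$. Here $y_j+x$ is the intersection with the hyperplane through $y_j$ orthogonal to $\ell_j^+$, and $\xi$ is the projection of the direction onto this hyperplane. The chart is symplectic. Let $U_j$ be a microlocally unitary quantization of it.

Let $\tilde W_j$ be a cutoff with symbol in $[0,1]$, microlocally the identity near $\WF W_j$ and microsupported within distance $r$ of it. Up to $O(h^\infty)$, the word \eqref{word} equals $U_n^*B_n\cdots B_1U_0W_0$, where
\[
 B_j=U_jW_jS_{K_j}\tilde W_{j-1}U_{j-1}^* .
\]

A regular step has one \emph{branch}, the graph of $\sigma_{K_j}$ over the open ball of radius $Cr$ about $\ell_j^-$. A glancing step has three branches, the parts of $(\kappa_-\times\kappa_+)\CC_i$, $i=0,1,2$, in the open ball of radius $C\eps$ about $(\ell_j^-,\ell_j^+)$. Here $C$ is a large fixed constant. Using charts $j-1$ and $j$, we regard branches as subsets of $\RR^{2m}\times\RR^{2m}$. A \emph{chord} is the difference of two points of the same branch.

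\begin{lemma}\label{lem_deep}
There are $c_0>0$ and $N_0$ with the following property. Call a regular step \emph{deep} if $\ell_j^-$ meets $\partial K_j$ at an angle at least $c_0$. For small $\eps$, any $N_0$ consecutive steps include a deep one.
\end{lemma}

\begin{proof}
By finite horizon and compactness, there are $L_0,\delta_0>0$ such that every segment of length $L_0$ reaches depth $\delta_0$ inside a scatterer. The sides of the polygon $y_1y_2\cdots$ have lengths in $[\rho,C]$, and they reach depth at most $C\eps$ in any scatterer. At a step which is not deep, the polygon turns by at most $2c_0+C\eps$. Take $N_0>L_0/\rho+1$. Then $N_0$ consecutive such steps would keep the polygon within $C(c_0+\eps)$ of a segment of length $L_0$. This is impossible when $c_0$ and $\eps$ are small.
\end{proof}

\begin{lemma}\label{lem_chord}
Write $Q(\delta)=\delta x\cdot\delta\xi$ for $\delta=(\delta x,\delta\xi)$. For a chord $(\delta^-,\delta^+)$ of step $j$, put $D=|\delta^-|+|\delta^+|$. Put $g=|\delta^-|$ if the step is deep, and $g=|\delta\xi^-|$ otherwise. Then
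\begin{align}
 Q(\delta^+)-Q(\delta^-)&\ge cg^2-C\eps D^2,\label{mono}\\
 |\delta^+|&\le C(|\delta^-|+|\delta\xi^+|).\label{growth}
\end{align}
\end{lemma}

\begin{proof}
Express the incoming lines in the chart defined by $\ell_j^-$ and $y_j$. The lines $\ell_{j-1}^+$ and $\ell_j^-$ are $O(\eps)$ apart. Up to an isometry of $\RR^m$, the chord $\delta^-$ therefore becomes
\[
 \delta=(\delta x^-+t\,\delta\xi^-,\delta\xi^-)+O(\eps D),\qquad \rho\le t\le C .
\]
Thus $Q(\delta)=Q(\delta^-)+t|\delta\xi^-|^2+O(\eps D^2)$. The pair $(\delta,\delta^+)$ lies within $O(\eps D)$ of the tangent space of the branch at $(\ell_j^-,\ell_j^+)$. For regular steps this is where we need $r$ small in terms of $\eps$. Again up to isometries, the tangent spaces are as follows.

For a line missing $K_j$, the tangent space is $\delta^+=\delta$. The same holds for the branch $\CC_0$, since $d\kappa_+=d\kappa_-$ on $\{\xi_1=0\}$.

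For a reflection at angle $\varphi$ with the boundary, it is $\delta x^+=\delta x$, $\delta\xi^+=\delta\xi+L\delta x$. The quadratic form of $L$ is $2\sin\varphi$ times the second fundamental form, evaluated on the projection of $\delta x$ along $\ell_j^-$ to the tangent plane. Hence $L\ge c\sin\varphi$.

The relations $\CC_1$ and $\CC_2$ have the same tangent space where $s=\xi_1=0$. It consists of the pairs of vectors tangent to $\{\xi_1=0\}$ whose difference is symplectically orthogonal to this hypersurface. Under $\kappa_\pm$ the hypersurface becomes the set of tangent lines. Its tangent space is $\{\mathbf n\cdot\delta x=0\}$, where $\mathbf n$ is the normal to $\partial K_j$ at $y_j$. For both branches we obtain
\[
 \delta x^+=\delta x,\qquad \mathbf n\cdot\delta x=0,\qquad \delta\xi^+-\delta\xi\in\RR\,\mathbf n .
\]

On each of these spaces $|\delta x^+|=|\delta x|$ and $Q(\delta^+)\ge Q(\delta)$. For a deep step, $Q(\delta^+)\ge Q(\delta)+c|\delta x|^2$. Both inequalities follow.
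\end{proof}

\begin{lemma}\label{lem_stab}
Let $\eps$ be small, and let $(\delta_j^-,\delta_j^+)$ be a chord of step $j$ for $1\le j\le n$. Then
\[
 \sum_{j=1}^n\big(|\delta_j^-|^2+|\delta_j^+|^2\big)\le C\Big(|\delta_1^-|^2+|\delta_n^+|^2+\sum_{j=1}^{n-1}|\delta_{j+1}^--\delta_j^+|^2\Big).
\]
The same holds for any interval of consecutive steps.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the left side and $E$ the bracket on the right. Summing \eqref{mono} and applying Cauchy--Schwarz gives
$c\sum g_j^2\le C\sqrt{E\Sigma}+C\eps\Sigma$.
By \eqref{growth},
\[
 |\delta_{j+1}^-|\le C\big(|\delta_j^-|+g_{j+1}+|\delta_{j+1}^--\delta_j^+|\big).
\]
Iterate this backwards until a deep step or the first step is reached. By Lemma \ref{lem_deep} this takes at most $N_0$ iterations, so $\Sigma\le C(\sum g_j^2+E)$. Hence $\Sigma\le C(\sqrt{E\Sigma}+\eps\Sigma+E)$, which gives the claim.
\end{proof}

\subsection{Summation over paths}
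In the next estimate a constant is lost only once for each group of steps, however long the group is.

\begin{proposition}\label{prop_path}
Choose a branch at each step, and divide the steps into $p$ groups of consecutive steps. Let $\Rel_k$ be the composition of the branches in the $k$-th group, assumed nonempty. If $A_k\prec\beta_k\Omega_{\Rel_k}$, then
\[
 \|A_p\cdots A_1\|\le h^{-2m}\prod_{k=1}^p(C\beta_k).
\]
\end{proposition}

\begin{proof}
Inserting \eqref{resid} $p+1$ times bounds the norm by
\[
 (2\pi h)^{-m(p+1)}\int\prod_{k=1}^p\beta_k\Omega_{\Rel_k}(z_{k-1},z_k)\,dz_0\cdots dz_p .
\]
We have
\[
 \Omega_{\Rel_k}(z,z')\le C\sum_{e\in\mathbf Z^{4m}}\la e\ra^{-4m-1}\,
 \mathbf 1\big\{\dist\big((z,z')-\sqrt h\,e,\Rel_k\big)\le C\sqrt h\big\},
\]
and the coefficients are summable. It suffices to fix $e_1,\dots,e_p$ and show that the paths $(z_0,\dots,z_p)$ satisfying all $p$ conditions occupy volume at most $h^{-2m}(Ch)^{m(p+1)}$.

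The endpoints $z_0,z_p$ range over sets of bounded diameter. At the cost of a factor $Ch^{-2m}$, we may confine each to a cube of side $\sqrt h$. Take two such paths $(z_k)$ and $(\tilde z_k)$. Each determines a nearby point of every $\Rel_k$, which we complete to a chain of points of the individual branches. The differences of the two chains are chords.

Inside a group these chords match exactly. The two paths have the same vectors $e_k$, so both chords at the $k$-th junction equal $z_k-\tilde z_k+O(\sqrt h)$. At the two ends the chords are $O(\sqrt h)$. Lemma \ref{lem_stab} gives $\sum_k|z_k-\tilde z_k|^2\le Chp$. A ball of radius $\sqrt{Chp}$ in $\RR^{2m(p+1)}$ has volume at most $(C'h)^{m(p+1)}$.
\end{proof}

\section{The hyperbolic dispersion estimate}\label{sec_disp}
We now show that all words decay exponentially, whatever the number of glancing steps.

\begin{theorem}\label{thm_disp}
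There are $r,c,C>0$, depending only on $X$, with the following property. For any family of flight operators which is finite modulo $\Gamma$, for small $h$ and all $n$, every word satisfies
\[
 \|W_nS_{K_n}\cdots W_1S_{K_1}W_0\|\le h^{-C}e^{-cn}.
\]
\end{theorem}

\begin{proof}
We first take $n=O(\log(1/h))$. At a glancing step, define for $\lambda,w\in\mathbf C$
\begin{align*}
 B_j(\lambda,w)&=U_jW_jF_+\big[1-\lambda(1-\Theta)+w\,\rr\big](h^{1/3}D_{x_1})F_-^{-1}\tilde W_{j-1}U_{j-1}^*\\
 &=B_j^0+\lambda B_j^1+wB_j^2 .
\end{align*}
At a regular step put $B_j^0=B_j$ and $B_j^1=B_j^2=0$. By Proposition \ref{prop_nf}, $B_j(1,1)=B_j+O(h^\infty)$. We shall estimate the operator-valued polynomial
\[
 \mathbf B(\lambda,w)=B_n(\lambda,w)\cdots B_1(\lambda,w)
\]
in two ways, and then interpolate.

\emph{Step 1: the $L^2$ bound.}
If $|\lambda-1|\le1$, the multiplier has modulus at most $1+2|w|$. By continuity, the principal symbols of $F_+$ and $F_-$ have equal modulus on $\{\xi_1=0\}$. The cutoffs localize both operators within $C\eps$ of one point of this set. Therefore $\|W_jF_+\|\,\|F_-^{-1}\tilde W_{j-1}\|\le1+C\eps$, and
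\begin{equation}\label{L2}
 \|\mathbf B(\lambda,w)\|\le e^{(C\eps+2|w|)n}\qquad\text{for }|\lambda-1|\le1 .
\end{equation}

\emph{Step 2: the wave packet bound.}
Let $\Omega_j$ be the sum of $\Omega_\Rel$ over the branches $\Rel$ of step $j$. We claim that
\begin{equation}\label{steps}
 B_j^0\prec C\Omega_j,\qquad B_j^1\prec C\Omega_j,\qquad B_j^2\prec C\eps^{1/4}\Omega_j .
\end{equation}
For $B_j^0$ this is Lemma \ref{lem_fio}. For the other two, insert \eqref{resid} on both sides of the multiplier. The outer factors are Fourier integral operators with uniformly bounded principal symbols and uniformly bi-Lipschitz canonical maps. Up to $O(h^\infty)$, they confine all variables within $C\eps$ of the reference point. Apply Lemma \ref{lem_fio} with $k=2$ to them, and Lemma \ref{lem_mult} to the multiplier. Integrating in the intermediate variables, with Peetre's inequality, gives \eqref{steps}.

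Divide the steps into blocks of length $T$, assuming that $T$ divides $n$. The product of the $B_j^0$ over one block is a Fourier integral operator. Its relation $\Rel$ is a composition of branches; if $\Rel$ is empty, the product is $O(h^\infty)$ and we discard it. Its principal symbol is at most $(1+C\eps)^T\le2$, provided $\eps$ is small in terms of $T$.

Let $\kappa^{(i)}$ be the composition of the first $i$ canonical maps in the block. Tangent vectors are limits of rescaled chords, so Lemma \ref{lem_stab} applies to them. Summing over an orthonormal basis and using that $d\kappa^{(i)}$ is symplectic, we get
\[
 T\le\sum_{i=1}^T\|d\kappa^{(i)}\|_{\rm HS}^2\le C\big(1+\|d\kappa^{(T)}\|_{\rm HS}^2\big).
\]
Thus $J(d\kappa^{(T)})\ge c\sqrt T$. By Lemma \ref{lem_fio}, the product is $\prec CT^{-1/4}\Omega_\Rel$, with $C$ independent of $T$.

Now expand each block of $\mathbf B(\lambda,w)$ into products of the $B_j^i$. Treat the product of the $B_j^0$ as a single group. In every other product, treat each step as its own group and use \eqref{steps}. Proposition \ref{prop_path}, whose proof is additive in the bounds, can be summed over the choices of branches. This yields
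\begin{equation}\label{paths}
 \|\mathbf B(\lambda,w)\|\le h^{-2m}\Big[CT^{-1/4}+C^T\big((1+|\lambda|+\eps^{1/4}|w|)^T-1\big)\Big]^{n/T}+O(h^\infty),
\end{equation}
locally uniformly in $(\lambda,w)$.

\emph{Step 3: interpolation.}
Fix $T$ with $CT^{-1/4}\le1/4$. Then fix $\tau\in(0,1)$ such that the bracket in \eqref{paths} is at most $1/2$ when $|\lambda|\le\tau$ and $|w|\le R$, where $R=\tau\eps^{-1/4}$. Neither $T$ nor $\tau$ depends on $\eps$. Take $n=n_0$, the least multiple of $T$ with $2^{n/2T}\ge2h^{-2m}$.

The function $\Psi=n^{-1}\log\|\mathbf B\|$ is subharmonic in each variable. For $|w|\le R$, \eqref{paths} gives
\[
 \Psi\le-c_1\quad\text{if }|\lambda|\le\tau,\qquad \Psi\le C_1\quad\text{if }|\lambda|\le2,
\]
with $c_1,C_1>0$ independent of $\eps$. At least a fraction $\tau/\pi$ of the circle $|\lambda-1|=1$ lies in $|\lambda|\le\tau$. On the rest of the circle we use \eqref{L2}. With $c_2=c_1\tau/\pi$, the mean value inequality gives
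\[
 \Psi(1,w)\le-c_2+C\eps+2|w|\le-c_2/4\qquad\text{for }|w|\le w_0,
\]
where $w_0=\min(c_2/4,1/2)$ and $\eps$ is small. The three circles theorem for the radii $w_0<1<R$ now shows that
\[
 \Psi(1,1)\le-(1-\beta)\frac{c_2}4+\beta C_1,\qquad \beta=\frac{\log(1/w_0)}{\log(R/w_0)} .
\]
Since $\beta\to0$ as $\eps\to0$, we can fix $\eps$ so that $\Psi(1,1)\le-c_2/8$. This also fixes $r$.

Every word of length $n_0$ thus has norm at most $e^{-c_2n_0/10}$ for small $h$. Cut an arbitrary word into words of length $n_0$, separated by unitary factors $S_K$, and one shorter word. The latter has norm at most $(1+O(h))^{n_0}\le2$. As $n_0\le C\log(1/h)$, the theorem follows.
\end{proof}

\section{Entropy bounds}\label{sec_ent}
In this section we combine Lemma \ref{lem_ent} with the estimates for words. The parameters $\eps$ and $r$ are those of Theorem \ref{thm_disp}.

Fix a finite Borel partition $\PP$ of $Y$, independent of $\mu$, such that on each atom:
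\begin{enumerate}
\item the pair $(K,K')$ formed by the current and the next scatterer is constant modulo $\Gamma$;
\item either all lines $\ell$ meet $K$, or none does;
\item the lines $\sigma_K\ell$ form a set of diameter at most $r/2$.
\end{enumerate}
Lines near the closure of the set in (3) are flights from $K$ to $K'$. For each atom $a$ we can therefore choose a flight operator $W^{a}$ which is microlocally the identity near that closure. We regard it as an operator on $\mathcal H$. Write $\PP^T=\bigvee_{j<T}P^{-j}\PP$, and let $H(\PP^T)$ be its Shannon entropy for $\bar\nu$.

Let $Y_\alpha$ be finitely many disjoint Borel sets, each contained in an atom $(a_1,\dots,a_T)$ of $\PP^T$. Choose compact sets $Z_\alpha\subset Y_\alpha$. On $Z_\alpha$, the first $T$ iterates of $P$ are compositions of fixed continuous maps $\sigma_K$. The scatterers skipped between returns stay at distance greater than $\rho$. By compactness, this distance exceeds $\rho+3\eta$ for small $\eta$. Near these orbit segments, the symbol of $\mathbf W$ is then $1$ for the pair prescribed by (1) and $0$ for the other pairs.

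Choose $0\le\pi_\alpha\le1$ equal to $1$ on $Z_\alpha$, with disjoint supports close to the $Z_\alpha$. By (F2),
\begin{equation}\label{good}
 M^T\Pi_\alpha=W^{a_T}\mathbf S\cdots W^{a_1}\mathbf S\,\Pi_\alpha+O(h^\infty).
\end{equation}
Complete the partition of unity by $\pi_*=1-\sum\pi_\alpha$. By choosing successively $Z_\alpha$, $\eta$ and $\pi_\alpha$, we can make each $p_\alpha$ arbitrarily close to $\bar\nu(Y_\alpha)$.

A fixed partition of unity writes $\mathbf W$ as a sum of at most $N$ flight operators, with $N$ independent of $T$ and $\eta$. We use this to expand $M^T\Pi_*$. A flight operator multiplied by $\Pi_\alpha$ or $\Pi_*$ is again a flight operator. So, up to $O(h^\infty)$ and a bounded factor on the right, a product as in \eqref{hyp} with $k$ indices equal to $*$ is a sum of at most $N^{Tk}$ words of length $nT-1$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let the $Y_\alpha$ be the atoms of $\PP^T$. By Theorem \ref{thm_disp}, \eqref{hyp} holds with $E_\alpha=cT$ and $E_*=cT-T\log N$. Apply Lemma \ref{lem_ent} and let $p_\alpha\to\bar\nu(Y_\alpha)$, so that $p_*\to0$. We find
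\begin{equation}\label{partition}
 H(\PP^T)\ge cT\qquad\text{for all }T .
\end{equation}
Hence $\hks(\bar\nu,P)\ge c$, and \eqref{abramov} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The limit of $H(\PP^T)/T$ is an affine function of the invariant measure. It is at most $\log\#\PP$, and it vanishes for measures carried by periodic points. By \eqref{partition}, the nonperiodic points have $\bar\nu$-measure at least $c/\log\#\PP$. Since $t_P\ge\rho$ and $\nu(Y)\ge c$, the first assertion follows.

Suppose the second assertion fails. Then there are eigenfunctions whose mass outside the $1/k$-neighborhood of $\gamma$ tends to zero as $k\to\infty$. Their eigenvalues tend to infinity, because $\gamma$ is a null set and eigenspaces have finite dimension. A subsequence has a semiclassical measure supported over $\gamma$. Every orbit in its support stays in a finite union of segments. It therefore has finitely many collision states and is periodic. This contradicts the first assertion.
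\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_half}]
For a point of $Y\setminus G$, the composition of the maps $\sigma_K$ along its first $T$ returns is smooth nearby. Let $J_T$ be the value of $J$ on its differential. Since $J$ is the norm of the $m$-th exterior power, a change of charts alters $J_T$ by a bounded factor.

Fix $b>0$. Let the $Y_\alpha$ be the pieces into which $Y\setminus G$ is cut by $\PP^T$ and by the value
\[
 k_\alpha=\lfloor\min(\log J_T,bT)\rfloor .
\]
Take $\supp\pi_\alpha$ inside a neighborhood of $Z_\alpha$ on which the $T$ steps have no tangency, each step either always hits or always misses its scatterer, and $\log J_T\ge k_\alpha-1$. This is possible by compactness and property (2).

Expand the product in \eqref{hyp} into words as above. From its rightmost block, keep only the last factor $\mathbf W$, and bound the rest of that block in norm by $2$. Consider any other block with index $\alpha\neq*$. The flight operator preceding it contains $\Pi_\alpha$, so the associated $\tilde W_j$ can be microsupported in the neighborhood just chosen. The product of the $T$ operators $B_j$ in this block is then a Fourier integral operator with principal symbol at most $1$. Its relation lies in a single composition of branches $\Rel$, with $\CC_0$ or $\CC_2$ at the glancing steps. By Lemma \ref{lem_fio}, it is $\prec Ce^{-k_\alpha/2}\Omega_\Rel$. We treat this block as one group.

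In a block with index $*$, we treat each step as its own group and use $B_j\prec C\Omega_j$, which follows from \eqref{steps}. Proposition \ref{prop_path} then gives \eqref{hyp} with
\[
 C_0=2m+1,\qquad E_\alpha=k_\alpha/2-C,\qquad E_*=-CT .
\]

Apply Lemma \ref{lem_ent} and let $p_\alpha\to\bar\nu(Y_\alpha)$. The partition formed by the $Y_\alpha$ and $G\cap Y$ is coarser than the join of $\PP^T$ with a partition into at most $bT+2$ sets. Therefore
\[
 H(\PP^T)+\log(bT+2)\ge\frac12\int_{Y\setminus G}\min(\log J_T,bT)\,d\bar\nu-C-CT\,\bar\nu(G\cap Y).
\]
Let $\bar t$ be the Birkhoff average of $t_P$. Then $\liminf T^{-1}\log J_T\ge\bar t\chi$ almost everywhere on $Y\setminus G$. Divide by $T$, apply Fatou's lemma as $T\to\infty$, and let $b\to\infty$. With \eqref{abramov} this gives
\[
 \hks(\mu)\ge\frac12\int_{Y\setminus G}\bar t\,\chi\,d\nu-C\nu(G\cap Y).
\]
Since $\chi$ and $G$ are invariant, the integral equals $\int_{Y\setminus G}t_P\chi\,d\nu=\int_{S^*X\setminus G}\chi\,d\mu$. Finally, $\rho\,\nu(G\cap Y)\le\mu(G)$.
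\end{proof}

\appendix
\section{Wave packets and the Airy multiplier}\label{app}
Here we prove Lemma \ref{lem_mult}. The variables $x_i,\xi_i$ with $i\ge2$ contribute Gaussian factors in $h^{-1/2}(x_i-x_i')$ and $h^{-1/2}(\xi_i-\xi_i')$. For the first variable put
\[
 s=\frac{x_1'-x_1}{\sqrt h},\qquad p=\frac{\xi_1+\xi_1'}{2\sqrt h}.
\]
Its contribution to the matrix element of a multiplier $f(h^{1/3}D_{x_1})$ has modulus
\[
 \pi^{-1/2}e^{-(\xi_1-\xi_1')^2/4h}|I_f|,\qquad I_f=\int f(h^{-1/6}t)\,e^{ist-(t-p)^2}\,dt .
\]
In the $(s,p)$-plane, the relations $\CC_0,\CC_1,\CC_2$ become the line $s=0$, the line $p=0$, and the parabola $4p=-\sqrt h\,s^2$. Let $D(s,p)$ be the distance to the parabola. It suffices to prove, for every $N$,
\begin{align}
 |I_\Theta|&\le C_N\big(\la s\ra^{-N}+\la p\ra^{-N}\big),\label{A1}\\
 |I_\rr|&\le C_N\eps^{1/4}\big(\la p\ra^{-N}+\la D(s,p)\ra^{-N}\big)\qquad\text{if }|p|\le\eps h^{-1/2}.\label{A2}
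\end{align}

For \eqref{A1}, replace $\Theta$ by $1$ if $p\ge0$ and by $0$ if $p<0$. The error is $O(e^{-p^2})$, and the remaining integral is $O(e^{-s^2/4})$.

For \eqref{A2} we use \eqref{airy}. The term $\rr_0$ contributes $O(h^{1/6}\la p\ra^{-N})$. The other term is an integral over $t<0$ with phase
\[
 \Phi(t)=st-\tfrac43h^{-1/4}|t|^{3/2}.
\]
With a smooth partition of unity, split it into integrals $I_l$ over $|t+l|<1$, for $l=0,1,2,\dots$.

For $l\le2$ we have $|\Phi''|\ge ch^{-1/4}$, and the amplitude has total variation $O(\la p\ra^{-N})$. Van der Corput's lemma gives $I_l=O(h^{1/8}\la p\ra^{-N})$. For $l>2\eps h^{-1/2}$ we have $|l+p|\ge l/2$, so these terms sum to $O(h^\infty)$. For small $h$, all the contributions so far are bounded by $\eps^{1/4}\la p\ra^{-N}$.

For the remaining $l$, put
\[
 \Lambda=h^{-1/4}l^{-1/2}\ge(2\eps)^{-1/2},\qquad s_l=-2h^{-1/4}l^{1/2}.
\]
The point $(s_l,-l)$ lies on the parabola. On $|t+l|<1$, the amplitude and its derivatives are $O(e^{-(l+p)^2/2})$, and
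\[
 \Phi'=s-s_l+O(\Lambda),\qquad |\Phi''|\ge c\Lambda,\qquad |\Phi^{(k)}|\le C_k\Lambda\quad(k\ge2).
\]
Let $C'$ be a large constant. If $|s-s_l|\le C'\Lambda$, van der Corput's lemma gains $\Lambda^{-1/2}$. In this case
\[
 D(s,-l)\le\tfrac14\sqrt h\,|s^2-s_l^2|\le C\sqrt h\,\Lambda|s_l|\le C .
\]
If $|s-s_l|>C'\Lambda$, integration by parts gains $|s-s_l|^{-N-1}$, while $D(s,-l)\le|s-s_l|$. In both cases
\[
 |I_l|\le C_N\eps^{1/4}e^{-(l+p)^2/2}\la D(s,-l)\ra^{-N}.
\]
Since $D(s,p)\le D(s,-l)+|l+p|$, summation over $l$ proves \eqref{A2}. \qed

\begin{thebibliography}{BCST02}

\bibitem[An08]{An} N.~Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008).

\bibitem[AKN09]{AKN} N.~Anantharaman, H.~Koch and S.~Nonnenmacher, \emph{Entropy of eigenfunctions}, in New Trends in Mathematical Physics, Springer, 2009.

\bibitem[AN07]{AN} N.~Anantharaman and S.~Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).

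\bibitem[BCST02]{BCST} P.~B\'alint, N.~Chernov, D.~Sz\'asz and I.~P.~T\'oth, \emph{Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem}, Ann. Henri Poincar\'e 3 (2002).

\bibitem[BT12]{BT} P.~B\'alint and I.~P.~T\'oth, \emph{Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard}, Nonlinearity 25 (2012).

\bibitem[BW13]{BW} D.~Baskin and J.~Wunsch, \emph{Resolvent estimates and local decay of waves on conic manifolds}, J. Differential Geom. 95 (2013).

\bibitem[Bo92]{Bo} E.~Bogomolny, \emph{Semiclassical quantization of multidimensional systems}, Nonlinearity 5 (1992).

\bibitem[Bu97]{Bu} N.~Burq, \emph{Mesures semi-classiques et mesures de d\'efaut}, Ast\'erisque 245 (1997).

\bibitem[BZ05]{BZ} N.~Burq and M.~Zworski, \emph{Bouncing ball modes and quantum chaos}, SIAM Rev. 47 (2005).

\bibitem[CR12]{CR} M.~Combescure and D.~Robert, \emph{Coherent States and Applications in Mathematical Physics}, Springer, 2012.

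\bibitem[CNR10]{CNR} E.~Cordero, F.~Nicola and L.~Rodino, \emph{Time-frequency analysis of Fourier integral operators}, Commun. Pure Appl. Anal. 9 (2010).

\bibitem[DS92]{DS} E.~Doron and U.~Smilansky, \emph{Semiclassical quantization of chaotic billiards: a scattering theory approach}, Nonlinearity 5 (1992).

\bibitem[DJN22]{DJN} S.~Dyatlov, L.~Jin and S.~Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022).

\bibitem[Fa81]{Fa} M.~Farris, \emph{Egorov's theorem on a manifold with diffractive boundary}, Comm. Partial Differential Equations 6 (1981).

\bibitem[GL93]{GL} P.~G\'erard and \'E.~Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).

\bibitem[Ha10]{Ha} A.~Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010).

\bibitem[Ik88]{Ik} M.~Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).

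\bibitem[Iv10]{Iv} O.~Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE 3 (2010); arXiv:0809.1060.

\bibitem[IL17]{IL} O.~Ivanovici and G.~Lebeau, \emph{Dispersion for the wave and the Schr\"odinger equations outside strictly convex obstacles and counterexamples}, C. R. Math. 355 (2017); see also O.~Ivanovici, arXiv:2012.08366.

\bibitem[LZ26]{LZ} Z.~Li and M.~Zworski, \emph{Bouncing-ball modes in ergodic billiards}, arXiv:2609.36501.

\bibitem[MS78]{MS} R.~Melrose and J.~Sj\"ostrand, \emph{Singularities of boundary value problems I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[MT]{MT} R.~Melrose and M.~Taylor, \emph{Near peak scattering and the corrected Kirchhoff approximation for a convex obstacle}, Adv. Math. 55 (1985); and \emph{Boundary Problems for Wave Equations with Grazing and Gliding Rays}, monograph.

\bibitem[No26]{No} S.~Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

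\bibitem[NSZ14]{NSZ} S.~Nonnenmacher, J.~Sj\"ostrand and M.~Zworski, \emph{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. 179 (2014).

\bibitem[Ri10]{Ri} G.~Rivi\`ere, \emph{Entropy of semiclassical measures in dimension 2}, Duke Math. J. 155 (2010).

\bibitem[SS95]{SS} H.~Smith and C.~Sogge, \emph{On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. 8 (1995).

\bibitem[SBT17]{SBT} D.~Sutter, M.~Berta and M.~Tomamichel, \emph{Multivariate trace inequalities}, Comm. Math. Phys. 352 (2017).

\bibitem[Va22]{Va} L.~Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, arXiv:2201.08259.

\bibitem[Wo85]{Wo} M.~Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[Ya21]{Ya} M.~Yang, \emph{Resolvent estimates for the magnetic Hamiltonian with singular vector potentials and applications}, arXiv:2112.10019.

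\bibitem[ZZ96]{ZZ} S.~Zelditch and M.~Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996).

\bibitem[Zw90]{Zw90} M.~Zworski, \emph{High frequency scattering by a convex obstacle}, Duke Math. J. 61 (1990).

\bibitem[Zw12]{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
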